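\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\textheight215truemm \textwidth145truemm 
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\K{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\Oh{\mathcal O}
\newcommand\Mbar{\overline M}
\newcommand\Hg{\mathrm{Hg}}
\newcommand\ev{\mathrm{ev}}
\newcommand\even{\mathrm{even}}
\newcommand\pure{\mathrm{pure}}
\newcommand\reg{\mathrm{reg}}
\newcommand\vir{\mathrm{vir}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{Singular minimal models bound\\ the Hodge numbers of smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

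\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex projective $n$-fold with canonical singularities and nef
canonical class, and let $a$ be the least discrepancy over its singular locus.
We show that the pure Hodge numbers $h^{p,q}$ of the regular locus of $X$ with
$\min(p,q)<a+2$ are lower bounds for the Hodge numbers of every smooth
projective variety $Y$ birational to $X$. If the singularities are isolated,
the whole intersection cohomology of $X$ embeds in the cohomology of $Y$ up to
Tate twists, and degree by degree when $\lfloor n/2\rfloor<a+2$. Degrees are
detected by $p$-adic estimates in quantum $K$-theory.
\end{abstract}

\section{Introduction}

Batyrev \cite{Ba} proved that birational smooth projective varieties with
trivial canonical class have equal Betti numbers. He also pointed out that this
fails once terminal singularities are allowed. In this note we prove an
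inequality which contains his theorem. It asks nothing of the canonical class of
one of the two varieties, and it allows the other one to be singular.

We work over $\C$, and cohomology has rational coefficients. For a smooth
variety $U$, let $H^i_\pure(U)$ be the weight $i$ part of $H^i(U)$, that is,
the image of the cohomology of any smooth compactification. If $X$ is a
projective $n$-fold with isolated singularities, then
$H^i_\pure(X_\reg)=IH^i(X)$ for $i\le n$. The \emph{coniveau} of a Hodge
structure $\tau$ is the least $p$ such that $\tau^{p,q}\ne0$ for some $q$.

\begin{thm}\label{main}
Let $X$ be a projective $n$-fold with canonical singularities and $K_X$ nef.
Let $a$ be the least discrepancy of a divisor with centre in the singular
locus, with $a=\infty$ if $X$ is smooth. Let $Y$ be any smooth projective
variety birational to $X$. Then every simple Hodge structure of coniveau $<a+2$
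occurs in $H^i(Y)$ at least as often as in $H^i_\pure(X_\reg)$. In particular,
\[
 h^{p,q}\bigl(H^{p+q}_\pure(X_\reg)\bigr)\le h^{p,q}(Y)
 \quad\text{if }\min(p,q)<a+2 .
\]
If the singularities are isolated and $\lfloor n/2\rfloor<a+2$, then the Hodge
structure $IH^i(X)$ is a direct summand of $H^i(Y)$ for all $i$.
\end{thm}

The last assertion covers smooth varieties and varieties with ordinary double
points in every dimension, and all isolated terminal singularities for
$n\le5$. If we forget Tate twists, no bound on the discrepancy is needed.

\begin{thm}\label{main2}
Let $X$ be a projective variety with isolated canonical singularities and $K_X$
nef, and let $Y$ be a smooth projective variety birational to $X$. Then
$IH^*(X)$ is a direct summand of $H^*(Y)$ up to Tate twists of its simple
factors. In particular, for every $k$,
\[
 \sum_{p-q=k}h^{p,q}\bigl(IH^{p+q}(X)\bigr)\le\sum_{p-q=k}h^{p,q}(Y).
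\]
\end{thm}

In Section~\ref{further} we give a version for smooth varieties whose canonical
class is not nef, in a range which is optimal.

Applied in both directions to two smooth minimal models, Theorem~\ref{main}
gives the equality of Betti numbers due to Batyrev and Wang \cite{Ba,Wa}, and
that of Hodge numbers due to Kontsevich (see also \cite{It}). This equality has
been extended to integral cohomology and to quantum products \cite{Mc,SS}. As
for inequalities, Wang \cite[Theorem~B]{Wa} showed that smooth minimal models
minimize $H^2$, and that singular ones minimize the group of Weil divisors.
I am not able to remove the condition on the coniveau from Theorem~\ref{main}
when $X$ is singular.

The idea that a local factor of quantum cohomology survives birational
transformations comes from the work of Iritani \cite{Ir} and of Katzarkov,
Kontsevich, Pantev and Yu \cite{KKPY}. Two things have to be added to it. First,
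the cohomology of a singular minimal model must be found inside such a factor.
We do this by comparing absolute and relative invariants \cite{MP}, as was done
for the class of a point in \cite{HLR}. Second, the factor carries no grading.
We recover degrees from divisibility by large primes, using Givental's adelic
theorem \cite{Gi}. The operator $\Theta$ which serves this purpose is a version
of the quantum Adams operations of \cite{BL}. For related uses of quantum
Steenrod operations see \cite{BLP,PS}.

\section{Rational curves on a resolution}

From now on $Z$ is a smooth projective $n$-fold such that
\begin{equation}\label{zar}
 K_Z\equiv\Lambda+\sum a_iD_i,\qquad a_i\ge a\ge0,
\end{equation}
where $\Lambda$ is a nef $\Q$-divisor and the $D_i$ are smooth prime divisors.
We put $U=Z\setminus\bigcup D_i$. For the theorems above, $Z$ is a log
resolution of $X$ with $U=X_\reg$. Note that $Z$ is not uniruled. We say that a
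class in $H^{2j}$ has \emph{degree} $j$.

\begin{dfn}
Let $P_0\subset H^*(Z)$ consist of the classes which restrict to zero on every
$D_i$. Let $I\subset H^*(Z)$ be the ideal spanned by the Gysin images of the
$H^*(D_i)$ and by the classes supported on algebraic subsets of codimension
$\ge a+2$. Let $P\subset P_0$ be the orthogonal complement of $I$.
\end{dfn}

By \cite[8.2.8]{De}, $P_0$ is dual to $H^*_\pure(U)$. Moreover, a simple Hodge
structure of coniveau $<a+2$ has the same multiplicity in $H^*(Z)/I$ as in
$H^*_\pure(U)$.

\begin{prop}\label{van}
The genus zero Gromov--Witten invariant
\[
 \langle\alpha\psi^k,\gamma_1\psi^{k_1},\dots,\gamma_m\psi^{k_m}\rangle_\beta
\]
of $Z$ vanishes in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $\alpha\in P$, and either some $D_i\cdot\beta\ne0$ or some
$\gamma_j\in I$;
\item[\rm(ii)] $\alpha\in P_0$, $k\ge n$, and all but at most one of the
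$\gamma_j$ lie in $H^{\ge2}(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $D_i\cdot\beta\ge0$ for all $i$. Then $K_Z\cdot\beta\ge0$,
and (ii) follows because the virtual dimension is $n-2+m-K_Z\cdot\beta$.

In (i) we may assume $\beta\ne0$, since $P\cup I=0$. If some
$D_i\cdot\beta>0$, then $[\Mbar_{0,1}(Z,\beta)]^\vir$ is an algebraic cycle of
dimension $\le n-2-a$. The virtual classes with more markings are its flat
pullbacks. So the invariant is the pairing of $\alpha$ with a class supported
in codimension $\ge a+2$, and it vanishes. If $\gamma_1$ is supported in
codimension $\ge a+2$, it is a sum of direct images under maps $g\colon B\to Z$
with $B$ smooth projective of dimension $\le n-2-a$. The same argument then
applies to the cycles $g^![\Mbar_{0,2}(Z,\beta)]^\vir$.

In the remaining cases there is a divisor $\iota\colon D=D_i\hookrightarrow Z$
such that either $D\cdot\beta<0$, or $D\cdot\beta=0$ and
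$\gamma_1=\iota_*\delta$. We use induction on the degree of $\beta$ with
respect to an ample class. We prove at the same time:
\begin{itemize}
\item[$(*)$] For each $i$, the connected genus zero relative invariants of
$(Z,D_i)$ of class $\beta$ with $D_i\cdot\beta>0$ which contain the insertion
$\alpha\psi^k$ vanish. In case (ii), the other interior insertions are assumed
to satisfy the condition in (ii).
\end{itemize}

Apply the degeneration formula \cite{Li} to the deformation of $Z$ to the normal
cone of $D$. Extend $\iota_*\delta$, if present, along the proper transform of
$D\times\mathbb A^1$, and extend all other insertions by pullback. Since
$\alpha|_D=0$, in every nonzero term $\alpha$ lies on a connected relative curve
in $(Z,D)$, of some class $\beta_0$ with $\beta-\beta_0$ effective. This curve is
not the whole curve, since either $D\cdot\beta<0$ or it does not carry
$\iota_*\delta$. Hence it meets $D$, and $D\cdot\beta_0>0\ge D\cdot\beta$. So
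$\beta_0$ has smaller degree than $\beta$, and the term vanishes by $(*)$.

It remains to prove $(*)$ for $\beta$. To a relative invariant with contact
conditions $(\mu_j,\delta_j)$, associate the absolute invariant with the same
interior insertions and the further insertions
$\iota_*(\delta_j)\psi^{\mu_j-1}$. This absolute invariant vanishes by what we
have just shown. By \cite[proof of Theorem~2]{MP}, the degeneration formula
expresses it as a nonzero multiple of the given relative invariant, plus terms
whose $(Z,D)$-parts are lower in an order without infinite descending chains.
In each such term $\alpha\psi^k$ again lies on a connected curve in $(Z,D)$
which meets $D$, together with some of the original interior insertions. So
these terms vanish by induction.
\end{proof}

Put $H=H^\even(Z)$. Until Section~\ref{hodge} we write $P$ and $I$ for their
even parts. Let $\K$ be a field of characteristic zero, and specialize the
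Novikov monomials to $Q^\beta=c(\beta)Q^{\deg\beta}$, where $c$ is a character
with values in $\K^*$. For $\sigma\in H\otimes\K[[Q]]$ with constant term of
degree $\ge2$, let $\star_\sigma$ be the quantum product, and define $L_\sigma$ by
\[
 (\gamma',L_\sigma\gamma)=(\gamma',\gamma)+\sum_{m,\beta}\frac{Q^\beta}{m!}
 \Bigl\langle\frac{\gamma'}{-z-\psi},\gamma,\sigma,\dots,\sigma
 \Bigr\rangle_{0,m+2,\beta}.
\]
Let $L_{\sigma,r}$ be obtained by replacing $Q^\beta$ with
$r^{K_Z\cdot\beta}Q^\beta$. Write $\sigma=\sigma^0+\sigma^+$, where $\sigma^0$ is
the component of degree zero. We use the standard identities
\begin{equation}\label{std}
\begin{gathered}
 -z\partial_bL_\sigma=L_\sigma\circ(b\,\star_\sigma),\qquad
 L_\sigma(z)^{-1}=L_\sigma(-z)^*,\\
 L_\sigma=e^{-\sigma^0/z}L_{\sigma^+},\qquad
 L_{\sigma+K_Z\log r}=r^{-K_Z/z}L_{\sigma,r}.
\end{gathered}
\end{equation}

\begin{dfn}
An operator $N$ on a graded vector space is \emph{unipotent} if $N-1$ strictly
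raises degrees. It is \emph{admissible} if
$N=1+\sum u_{e,m}z^{-e}r^m$, with $e\in\Z$ and $m\ge0$, where $u_{e,m}$ raises
degrees by at least $\max(1,e+m)$.
\end{dfn}

Admissible operators form a group. Let $E=\Hom(H/I,P)\subset\End H$, graded by
the amount by which a map raises degrees.

\begin{cor}\label{adm}
The map $\mu\mapsto L_{\sigma,r}^{-1}\,\mu\,L_{\sigma,r}$ is an admissible
operator on $E$. If $\alpha\in P$ has degree $\ge k$, then
$(\alpha\,\star_\sigma)\in E^{\ge k}$.
\end{cor}

\begin{proof}
We may assume $\sigma^0=0$. By Proposition~\ref{van}(i), $L_{\sigma,r}$ preserves
$P$ and $I$, and $\alpha\,\star_\sigma$ kills $I$ and has image in $P$. In the
induced maps only classes with $K_Z\cdot\beta=\Lambda\cdot\beta\ge0$ occur. By the
dimension formula, a term $Q^\beta z^{-e}$ of $L_\sigma$ raises degrees by at least
$e+K_Z\cdot\beta$. A term $Q^\beta$ of $\alpha\,\star_\sigma$ raises them by at
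least $k+K_Z\cdot\beta$.
\end{proof}

\section{Quantum $K$-theory and $p$-adic estimates}

Let $Y$ be a smooth projective variety birational to $Z$, and let $T=\C^*$.

\begin{lem}\label{cob}
There are a common affine open set $U_0$ of $Z$ and $Y$, and a smooth projective
$T$-variety $W$ containing $U_0\times\PP^1$ as an invariant open set, such that
the closures of $U_0\times0$ and $U_0\times\infty$ are fixed components
isomorphic to $Z$ and $Y$. There is an equivariant line bundle $\mathcal L$ on
$W$ which is trivial on $U_0\times\PP^1$ and ample on $Y$.
\end{lem}

\begin{proof}
Choose $U_0$ so that its complements are the supports of very ample effective
divisors $B_Z$ and $B_Y$. For $m\gg0$ consider the subspaces
\[
 V_0=H^0(B_Z),\quad V_1=H^0(2B_Z),\quad V_{m-1}=H^0(2B_Y),\quad V_m=H^0(B_Y)
\]
of $\C[U_0]$. Take the closure of the image of $U_0\times T$ under the linear
system $\sum t^jV_j$. Since $V_j\subset H^0((j+1)B_Z)$, the open set where $V_0$
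does not vanish is the total space of $\Oh_Z(-B_Z)$. In the same way, the open
set where $V_m$ does not vanish is the total space of $\Oh_Y(-B_Y)$. Let $W$ be
an equivariant resolution which is an isomorphism over the smooth locus. The
closure of the inverse image of $B_Y$ in $\Oh_Y(-B_Y)$ defines $\mathcal L$.
\end{proof}

Let $Z_0=Z$, $Z_1=Y$, $Z_2,\dots$ be the fixed components of $W$. Let $K$ be the
topological $K$-group $K^0_T(W)\otimes\Q$. It is free over
$\Q[\lambda^{\pm1}]=K^0_T(\mathrm{pt})\otimes\Q$. Restriction and the Chern
character identify $K\otimes\Q(\lambda)$ with
$\bigoplus H^\even(Z_j)\otimes\Q(\lambda)$. We put $s=\lambda-1$ and
$\K=\Q((s))$.

Fix an ample class on $W$. For $t,u\in K$ put
\[
 S_t(u)=u+\sum_{m,\beta}\frac{Q^{\deg\beta}}{m!}\,
 \ev_{1*}\Bigl(\frac{\Oh^\vir\otimes\ev_2^*u\otimes\ev_3^*t\otimes\cdots
 \otimes\ev_{m+2}^*t}{1-q\mathbb L_1}\Bigr),
\]
where $\mathbb L_1$ is the cotangent line bundle on $\Mbar_{0,m+2}(W,\beta)$.
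Write $S=S_0$. The quantum $K$-ring $A=(K[[Q]],\bullet)$ is commutative and
associative, and at $t=0$ one has
\begin{equation}\label{qde}
 (1-q)\,\partial_bS=S\circ(b\,\bullet)
\end{equation}
\cite{Le,IMT}. For a prime $p$ and $b\in K^0_T(W)$, define $S'_b(u)$ by the same
sum over $\beta$ with $m=p$ and $t=b$, replacing the factor $1/m!$ by $1/p$ times
the trace of a cyclic permutation of these $p$ markings. The coefficients of $S$
and $S'_b$ are rational functions of $\lambda$ and $q$. By localization, their
denominators divide products of factors $1-\lambda^jq^m$ with $m\ge1$.

Let $\Psi^m$ act on $K$ by the Adams operation, and on operators by conjugation.
On the variables let it act by $Q\mapsto Q^m$ and $q\mapsto q^{m^2}$. So
$\Psi^m$ sends $\lambda$ to $\lambda^m$, and it multiplies a constant operator of
degree $d$ by $m^d$. Let $\nu$ be a variable with $\nu^2=0$, fixed by $\Psi^m$.

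\begin{thm}[Givental {\cite[Theorem~1]{Gi}}]\label{adelic}
Expand first in $s$, and then in $q$ at a root of unity $\xi$ of order $m$.
\begin{enumerate}
\item[\rm(i)] If $m=1$, the columns of $S_t$ generate over the power series in
$q-1$ a tangent space to the cone of fake quantum $K$-theory. The same holds for
$S+\nu S'_b$.
\item[\rm(ii)] If $m>1$, then
$S+\nu S'_b=\Delta\circ\Psi^m(S+\delta_{m,p}\,\nu\,\partial_bS)\circ G$, where
$G$ is regular and invertible at $\xi$. Up to a regular invertible scalar,
$\Delta$ is multiplication by $\prod\delta(y)$. Here $y$ runs through the Chern
roots of $T_W^*$ in $K$-theory, and $\delta(y)$ is the Euler--Maclaurin expansion
of
\[
 \prod_{j\ge0}\frac{1-y^mq^{m^2j}}{1-yq^j},
\]
which is regular at $\xi$.
\end{enumerate}
\end{thm}

This is the derivative of Givental's statement with respect to his input
$\mathbf t_1$, written in the original variable $q$. To obtain $S+\nu S'_b$ one
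takes $\mathbf t_p=\epsilon b$ and $\nu=\epsilon^p$. The equivariant form follows
by applying it to the fibre classes of the bundles
$W\times^T(\C^{M+1}\setminus0)\to\PP^M$. (Omitting the factor $j=0$ in $\delta$
would make no difference below.)

The coefficients of all these operators are quotients of power series in $s$
and $q-\xi$. So the theorem says that $G$ and $G^{-1}$ are power series in these
two variables. We may therefore expand the identities again in the opposite
order, that is, at $q=\xi$ over the field $\K(\xi)$.

\begin{prop}\label{one}
Put $q=e^z$. Over $\K((z))[[Q,t]]$ one has
\[
 S_t=\Bigl(\bigoplus_jM_j\,L^{Z_j}_{\sigma_j(t)}\Bigr)\circ G_1(t),
\]
where $G_1$ is regular and invertible at $z=0$, and $M_j$ is multiplication by
the exponential of an element of $z^{-1}H^{>0}(Z_j)\otimes\K[[z]]$. At $t=0$, the
maps $\phi_j(b)=\partial_b\sigma_j$ form an isomorphism of algebras
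\[
 A\otimes\K[[Q]]\cong\prod_j\bigl(H^\even(Z_j)\otimes\K[[Q]],\star_{\sigma_j}\bigr)
\]
which is restriction modulo $Q$. At $z=0$ one has
\begin{equation}\label{conj}
 (b\,\bullet)=G_1^{-1}\Bigl(\bigoplus\phi_j(b)\,\star_{\sigma_j}\Bigr)G_1 .
\end{equation}
\end{prop}

\begin{proof}
By \cite[\S5]{GT} and the quantum Riemann--Roch theorem \cite{CG}, the fake cone
is the cone of the cohomological theory of $W$ twisted by the Todd class of
$T_W$. By virtual localization, a point of this cone, restricted to $Z_j$ and
expanded at $z=0$, lies on the cone of $Z_j$ twisted by this Todd class and by
the inverse Euler class of the normal bundle. See \cite{Br,FL,Ir}; the Todd
twisting is multiplicative under gluing, so it is simply carried along.

By \cite{CG} again, the latter cone is $M_j$ times the untwisted cone of $Z_j$,
with the Novikov variables rescaled by a character. The tangent spaces of the
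untwisted cone are generated by the operators $L_\sigma$. This gives the
factorization. Modulo $(Q,t)$, the operator $G_1$ is multiplication by a unit.
Differentiating in $t$ and comparing (\ref{std}) with (\ref{qde}) gives
(\ref{conj}), and the statement about algebras follows.
\end{proof}

Let $\zeta$ be a primitive $p$th root of unity, and let $G$ be as in
Theorem~\ref{adelic} for $\xi=\zeta$ and $\nu=0$. Define
\[
 \Theta(b)=G^{-1}\,\Psi^p(b\,\bullet)\,G\big|_{q=\zeta}.
\]
This is $\Psi^p$-semilinear in $b$. Modulo $Q$ it is multiplication by
$\Psi^p(b)$.

\begin{prop}\label{poly}
If $b\in A$, then $\Theta(b)$ preserves $A\otimes\Q(\zeta)$. In other words, its
coefficients are Laurent polynomials in $\lambda$.
\end{prop}

\begin{proof}
We may assume $b\in K^0_T(W)$. By Theorem~\ref{adelic}(ii), $S^{-1}S'_b$ is
regular at $(\lambda,q)=(1,\xi)$ if $\xi^p\ne1$. At $(1,1)$ it becomes regular after
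multiplication by $1-q$, by (i) and the quantum differential equation. At
$(1,\zeta)$ it differs by a regular operator from
\[
 G^{-1}\Psi^p(S^{-1}\partial_bS)\,G=\frac{G^{-1}\Psi^p(b\,\bullet)\,G}{1-q^{p^2}}.
\]
Every component of a curve $\lambda^jq^m=1$ with $m\ge1$ passes through a point
$(1,\xi)$. So $p(1-q^p)S^{-1}S'_b$ has no poles on $(\C^*)^2$. Its value at
$q=\zeta$ is $\Theta(b)$.
\end{proof}

We write $\phi=\phi_0$ and $\sigma=\sigma_0(0)$. Define
\[
 J^k=\{b\in A\otimes\K[[Q]] : \phi_j(b)=0\text{ for }j\ne0,\
 \phi(b)\in P\otimes\K[[Q]]\text{ has degree}\ge k\}.
\]
This is an ideal by Corollary~\ref{adm}. Let $O=\Z[\lambda]_{(p)}$ be the ring of
the Gauss valuation on $\Q(\lambda)$. The main result of this section is the
following.

\begin{thm}\label{est}
The module $J^k$ has a basis defined over $\Q(\lambda)[[Q]]$. If $b\in J^k$ is
defined over this ring and $l\ge1$, then there is a constant $C$ such that, for
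almost all $p$, the coefficients of $Q^j$ in $\Theta(b)$ with $j<pl$ have entries in
\[
 p^k(\zeta-1)^{-C}O[\zeta].
\]
\end{thm}

We first fix some language. The coefficients of $b$ and of the series in
Proposition~\ref{one} generate a countable subfield $\K_0\ni\lambda$ of $\K$.
For each $p$ we choose a valuation ring $\Oh$ of $\K$ dominating $O$, in such a
way that each $x\in\K_0$ satisfies $\Psi^p(x)\in\Oh$ for almost all $p$.

Such a choice exists. A finitely generated $\Z[\lambda]$-subalgebra of $\K_0$ has
a prime over $(p)$ for almost all $p$. Take a valuation ring of $\K$ centred at
this prime, and apply the automorphism $\Psi^p$ of $\K$. Then exhaust $\K_0$ by
such subalgebras, slowly as $p$ grows.

Put $q=\zeta e^z$ and $w=pz=\log q^p$.

\begin{dfn}
A series $h\in\K(\zeta)((z))[[Q]]$ depending on $p$ is \emph{tame} if for all $l$
and $M$ there is a $C$ such that, for almost all $p$, its coefficients of $Q^j$
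with $j<pl$ lie in
\[
 (q^p-1)^{-C}\Oh[q]+z^M\K(\zeta)[[z]].
\]
\end{dfn}

Tame series form a ring containing $w^{\pm1}$. Elements of the local ring
$R=O[q]_{(p,q-1)}$ are tame, because $O[q]/(q^p-1)^M$ is local. The cyclotomic
polynomial $\Phi_p$ is monic and irreducible over $\K$. Taking $M=1$ and dividing
by $\Phi_p^C$, we obtain:
\begin{equation}\label{value}
 \text{if $h$ is tame and regular, then }
 h|_{q=\zeta}\in(\zeta-1)^{-C}\Oh[\zeta][Q]\ \bmod Q^{pl}.
\end{equation}

\begin{lem}\label{delta}
Let $r=p^{-1}\prod_{i=1}^{p-1}(1-q^i)$, so that $r=1$ at $q=\zeta$. Up to a scalar,
$\Delta|_Z=r^{K_Z/w}\Delta'$, where $\Delta'$ is tame and unipotent.
\end{lem}

\begin{proof}
We have $\delta(y)/\delta(q^py)=\rho(y)$, where
\[
 \rho(y)=\frac{1-y^p}{\prod_{i=0}^{p-1}(1-q^iy)}
\]
equals $1$ at $q=\zeta$. With $\partial=y\,\partial/\partial y$, the
Euler--Maclaurin formula reads
\[
 \partial\log\delta=-\sum_{j\ge0}\frac{B_j}{j!}\,w^{j-1}\partial^j\log\rho .
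\]
The Chern roots of $T_W^*|_Z$ are $e^{x_1},\dots,e^{x_n}$ and
$\lambda^{\pm1}e^{x_0}$. The $x_i$ are nilpotent, and $x_1+\dots+x_n=K_Z$. So we
need the values of $\partial^j\log\rho$ at $y=1$ and at $y=\lambda^{\pm1}$.

At $y=\lambda^{\pm1}$ all of them are tame, since $\rho\in1+\Phi_pR$ and all
factors of $\rho$ are units in $R$. At $y=1$ those with $j\ge1$ are tame. Indeed,
each Taylor coefficient of $\log\bigl((1-e^{px})/p(1-e^x)\bigr)$ is $p$-integral
for large $p$, and $(1-q^i)/(1-q)$ is a unit in $R$ for $0<i<p$. The only
remaining value is $\log\rho(1)=-\log r$. It contributes the factor $r^{K_Z/w}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{est}]
Regard $E$ as a subspace of $\End\bigl(\bigoplus H^\even(Z_j)\bigr)$, and fix a
$\Q$-linear projection $\varpi$ onto it. For $\mu\in E$ put
$\Sigma(\mu)=S^{-1}\mu S$. Since $\varpi\Sigma\equiv1\bmod Q$, there is a unique
Gauss factorization
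\[
 \varpi\Sigma=B\circ N,
\]
where $N$ is unipotent and $B$ does not raise degrees. The coefficients of $N$
lie in $\Q(\lambda,q)$. Uniqueness of the factorization has the following
consequence.
\begin{itemize}
\item[$(\dagger)$] Suppose that near some value of $q$ we have
$\Sigma=\Gamma\circ N'$, with $\Gamma$ regular and $N'$ unipotent. Then
$NN'^{-1}$ and $\Sigma N^{-1}$ are regular there.
\end{itemize}
Indeed, $\varpi\Gamma$ is regular, and it is unipotent modulo $Q$. So its Gauss
factors $B$ and $NN'^{-1}$ are regular.

\emph{Step 1: the point $q=1$.} By Corollary~\ref{adm}, the operator
\[
 N_r(\mu)=(M_0L_{\sigma,r})^{-1}\mu\,(M_0L_{\sigma,r})
\]
is admissible. By Proposition~\ref{one}, $(\dagger)$ applies with $N'=N_1$ and
$\Gamma(\mu)=G_1^{-1}\mu G_1$. So $N$ has a pole of order $\le2n$ at $q=1$, and
$\Sigma N^{-1}$ is regular there. By (\ref{conj}) and Corollary~\ref{adm}, an
element $b$ lies in $J^k$ if and only if $(b\,\bullet)$ lies in the image of
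$E^{\ge k}$ under $\Gamma|_{q=1}$. This is also the image of $E^{\ge k}$ under
$\Sigma N^{-1}|_{q=1}$, which proves the first assertion.

\emph{Step 2: the point $q=\zeta$.} Here $\Psi^p$ replaces the variable $z$ of
Step~1 by $pw$. By (\ref{std}), for $r=e^{\kappa z}$ we have
\[
 r^{-K_Z/z}L_{\sigma,r}=L_{\sigma+\kappa zK_Z}=L_\sigma\Pi_\kappa,
\]
where $\Pi_\kappa$ is a power series in $z$ and $Q$ with coefficients polynomial
in $\kappa$, and $\Pi_\kappa|_{z=0}=\exp(-\kappa K_Z\star_\sigma)$. Apply
$\Psi^p$ to this identity, leaving $r$ and $\kappa$ untouched. Then substitute the
$r$ of Lemma~\ref{delta}. This is allowed because $\kappa=(\log r)/pw$ is regular.
Theorem~\ref{adelic}(ii) now gives $\Sigma=\Gamma\circ N'$, with
\[
 N'(\mu)=(\Psi^pN_r)(\Delta'^{-1}\mu\,\Delta'),\qquad
 \Gamma(\mu)=\widetilde G^{-1}\mu\,\widetilde G,\qquad
 \widetilde G=\Psi^p(\Pi_\kappa^{-1}G_1)\,G .
\]
Here $\Pi_\kappa$ acts as the identity on the summands with $j\ne0$.

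A term of degree $d$ of $N_r$ which contains $z^{-e}r^m$ acquires the factor
\[
 p^d(pw)^{-e}r^m=p^{d-e-m}\,w^{-e}(pr)^m .
\]
We have $m\ge0$, $d\ge e+m$ and $pr\in\Z[q]$. Hence $N'$ is tame, and so is its
inverse. By $(\dagger)$, $\Sigma N^{-1}$ is regular at $\zeta$. Moreover, modulo
$Q^{pl}$ the order of the pole of $N$ at $\zeta$ is bounded independently of $p$.

\emph{Step 3: integrality.} The Taylor coefficients of $S$ at $q=0$ are
endomorphisms of the integral group $K^0_T(W)$. So they have entries in $O$ for
almost all $p$. The factors $1-\lambda^jq^m$ with $j\ne0$ are units in $R$. So
are the cyclotomic polynomials $\Phi_m(q)$, unless $m$ is a power of $p$. By
Theorem~\ref{adelic}(ii), $\Phi_m(q)$ with $m>1$ does not occur in the
denominators modulo $Q^m$.

It follows that modulo $Q^{p^2}$ the operators $\Sigma$ and $N^{\pm1}$ have
entries in $R[1/(q^p-1)]$. By Steps 1 and 2, $\Sigma N^{-1}$ has entries in $R$
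modulo $Q^{p^2}$, and $N$ is tame. Therefore the regular operator
\[
 \Gamma=(\Sigma N^{-1})\,N\,N'^{-1}
\]
of Step~2 is tame.

Finally, let $\mu=(\phi(b)\,\star_\sigma)\in E^{\ge k}$. It commutes with
$\Pi_\kappa|_{z=0}$. So (\ref{conj}) gives
$\Theta(b)=\Gamma|_{q=\zeta}(\Psi^p\mu)$. Modulo $Q^{pl}$, the entries of
$\Psi^p\mu$ lie in $p^k\Oh$ for almost all $p$. The theorem now follows from
(\ref{value}). Indeed, the coefficients of $\Theta(b)$ lie in $\Q(\zeta,\lambda)$
by Proposition~\ref{poly}, and $\Oh[\zeta]\cap\Q(\zeta,\lambda)=O[\zeta]$.
\end{proof}

\section{The Hodge numbers}\label{hodge}

Put $\widehat A=A\otimes\Q[[s,Q]]$. Let $F$ be the fraction field of
$\Q[[s,Q]]$, and let $F'=\K((Q))\supset F$.

Let $\Hg$ be the Hodge group of $\bigoplus H^\even(Z_j)$. It is reductive. Two
simple Hodge structures are isomorphic as $\Hg$-modules exactly when they differ
by a Tate twist. All Gromov--Witten classes used above are algebraic, so $\Hg$
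acts on the algebra $\widehat A\otimes F$, and the maps $\phi_j$ are equivariant.
Simple $\Hg$-modules remain simple over $F'$, because a division algebra over
$\Q$ remains a division algebra over $\Q((s))((Q))$. So we may compare
multiplicities over any subfields of $F'$. We write $V_1\le V_2$ if no
multiplicity in $V_1$ exceeds that in $V_2$.

Let $\chi_0(b)$ and $\chi_1(b)$ be the components of degree zero of $\phi_0(b)$ and
$\phi_1(b)$.

\begin{prop}\label{galois}
There are a quadratic extension $F_2$ of $F$ and a local factor $A_0$ of
$\widehat A\otimes F$, with residue field $F_2$, such that $\chi_0$ and $\chi_1$
are induced by the two embeddings of $F_2$ in $F'$.
\end{prop}

\begin{proof}
Choose a point $x\in U_0$ which lies on no rational curve of $Z$, and let
$C=x\times\PP^1\subset W$. A stable map of genus zero whose image meets $C$ has
image in $C$. Near such maps the moduli space is the product of $U_0$ with the
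moduli space for $\PP^1$. Hence restriction to $C$ intertwines the operators
$S_t$ of $W$ and of $C$. By (\ref{qde}), it is a homomorphism from $A$ to the
equivariant quantum $K$-ring of $\PP^1$, which is
\[
 \Q[\lambda^{\pm1}][[Q]][y]\big/\bigl((1-y)(1-\lambda y)-Q^d\bigr),
 \qquad d=\deg C.
\]
The discriminant $s^2+4\lambda Q^d$ is a square in $F'$, but not in $F$. So over
$F$ this ring is a quadratic field $F_2$. Its two embeddings in $F'$ correspond to
the two fixed points of $C$.

By Proposition~\ref{one}, the restriction of $S_t$ to the point $C\cap Z_j$, for
$j=0,1$, is $e^{-\sigma_j^0(t)/z}$ times a regular unimodular row. This property
determines $\sigma_j^0(t)$, which is therefore the same for $W$ and for $C$.
Differentiating in $t$, we see that $\chi_0$ and $\chi_1$ are induced by the two
embeddings. They are distinct, so $\widehat A\otimes F\to F_2$ is surjective.
\end{proof}

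The Artinian ring $A_0$ is an $F_2$-algebra in a unique way, and $\Hg$ acts on it
$F_2$-linearly. Thus every $\Hg$-stable ideal $V\subset A_0$ splits as
\begin{equation}\label{split}
 V\otimes_FF'=V'\oplus V'',\qquad V'\subset H^\even(Z)\otimes F',\quad
 V''\subset H^\even(Y)\otimes F',
\end{equation}
where $V'$ and $V''$ have the same multiplicities. Note that $A_0'$ is the local
factor of $(H\otimes F',\star_\sigma)$ at the maximal ideal $H^{>0}\otimes F'$.

\begin{prop}\label{even}
If $2k\ge n$, then $P\cap H^{2k}(Z)\le H^{2k}(Y)$.
\end{prop}

\begin{proof}
Let $\eta=[\mathcal L]-1\in A$. It vanishes on $C$, so $\chi_0(\eta)=0$. By
Corollary~\ref{adm}, $\eta\bullet J^k\subset J^{k+1}$. Hence the kernel $J$ of
$\eta$ on $J^k$ satisfies
\[
 P\cap H^{2k}(Z)\le J\otimes F' .
\]
By Theorem~\ref{est}, $J$ has a basis $v_1,\dots,v_e$ defined over
$\Q(\lambda)[[Q]]$. Let $V$ be the smallest $F$-subspace of $\widehat A\otimes F$
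such that $V\otimes F'\supset J$. It is an $\Hg$-stable ideal in $A_0$, and it is
killed by $\eta$.

We claim that for every $b\in V\cap\widehat A$,
\begin{equation}\label{limit}
 (b\bmod Q)|_Y\in H^{\ge2k}(Y)[[s]].
\end{equation}
Consider linear forms $\ell\colon\widehat A\to\Q[[s,Q]]$. They form a product of
copies of $\Q$. Each coefficient of $\ell(v_i)\in\Q((s))[[Q]]$, and each coefficient
of $\ell(b)$, depends on only finitely many coordinates of $\ell$. If all
$\ell(v_i)$ vanish, then $\ell(b)=0$ by the definition of $V$. Therefore each
coefficient of $\ell(b)$ is a fixed finite $\Q$-linear combination of
coefficients of the $\ell(v_i)$. These identities remain valid for forms with
coefficients in any finite dimensional $\Q$-vector space.

Let $\mathcal C$ be the operator
$\sum c_{ij}\lambda^iQ^j\mapsto\sum c_{pi,pj}\lambda^iQ^j$. By
Proposition~\ref{poly} we can define
\[
 \ell_p(u)=\mathcal C\bigl(\Theta(u)(1)|_Y\bigr)\in
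 H^\even(Y,\Q(\zeta))[\lambda^{\pm1}][[Q]],\qquad u\in A .
\]
This form is linear over $\Q[\lambda^{\pm1}][[Q]]$, so it extends to
$\widehat A$. Modulo $Q$, it is restriction to $Y$ followed by multiplication by
$p^j$ on $H^{2j}(Y)$.

Given $l$, choose a nonzero polynomial $g(\lambda)$ which clears the denominators
of the $v_i$ modulo $Q^l$. By Theorem~\ref{est}, for almost all $p$ the
coefficients of $\ell_p(gv_i)$ modulo $Q^l$ have $p$-adic valuation at least
$k-C/(p-1)$. The same holds for $\ell_p(v_i)$, because $g$ is a unit in
$\Z_{(p)}((s))$ for almost all $p$. Consequently each fixed coefficient of
$\ell_p(b)$ has valuation $>k-1$ for almost all $p$. But a nonzero component of
degree $j<k$ in $(b\bmod Q)|_Y$ would give a coefficient of valuation $j$ for
almost all $p$. This proves (\ref{limit}).

For a subspace of $\widehat A\otimes F'$, call its \emph{limit} the reduction
modulo $Q$ of its intersection with $A\otimes\K[[Q]]$. Passing to the limit
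preserves multiplicities. The ring $\K[[Q]]$ is the completion of the discrete
valuation ring $\Q[[s,Q]]_{(Q)}$. So the limit of $V\otimes F'$ is spanned by the
reductions of elements of $V\cap\widehat A$. By (\ref{limit}), the limit of $V''$
lies in $H^{\ge2k}(Y)\otimes\K$. It is killed by $\eta|_Y$, and hence by the ample
class $h=c_1(\mathcal L|_Y)$.

Since $2k\ge n$, the hard Lefschetz theorem shows that $h$ maps
$\bigoplus_{j\ge k}H^{2j}(Y)$ onto $\bigoplus_{j>k}H^{2j}(Y)$. Its kernel is
therefore isomorphic to $H^{2k}(Y)$ as an $\Hg$-module. Altogether,
\[
 P\cap H^{2k}(Z)\le J\otimes F'\le V'\le V''\le H^{2k}(Y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove the first assertion for any $U\subset Z$ as in (\ref{zar}). For even
$i\le n$ it follows from Proposition~\ref{even} by Poincar\'e duality.

For odd $i\le n$, choose an elliptic curve $\mathcal E$ without complex
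multiplication such that $\operatorname{Sym}^2H^1(\mathcal E)$ is not a
representation of the Hodge group of $H^*(Z)\oplus H^*(Y)$. This excludes only
countably many curves. By Goursat's lemma, adding the summand $H^1(\mathcal E)$
replaces that group by its product with $\mathrm{SL}_2$. So for a simple Hodge
structure $\tau$ occurring in $H^i_\pure(U)$, the structure
$\tau\otimes H^1(\mathcal E)$ is simple, of the same coniveau. Its multiplicities
in $H^{i+1}_\pure(U\times\mathcal E)$ and $H^{i+1}(Y\times\mathcal E)$ are those
of $\tau$ in $H^i_\pure(U)$ and $H^i(Y)$. Now apply the even case to
$Z\times\mathcal E$ and $Y\times\mathcal E$.

For $i>n$, the hard Lefschetz theorem shows that $H^i_\pure(U)$ is a quotient of
$H^{2n-i}_\pure(U)(n-i)$, while $H^i(Y)\cong H^{2n-i}(Y)(n-i)$. Removing the twist
lowers the coniveau, so this case follows from the previous ones.

Finally, a Hodge structure of weight $i\le n$ has coniveau at most
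$\lfloor n/2\rfloor$. This gives the statement on $IH^i(X)$ for $i\le n$. The
remaining degrees follow by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $P_2\subset P_1\subset P_0\cap H^\even(Z)$ be Hodge substructures with
$(P_1,P_2)=0$. We show that
\begin{equation}\label{hull}
 P_1\oplus P_2\le H^\even(Y).
\end{equation}
By (\ref{split}), it suffices to prove this with $A_0'$ in place of $H^\even(Y)$.

Let $b\in H^{>0}\otimes\K[[Q]]$ be a power of $Q$ times the unit of the factor
complementary to $A_0'$. Consider the operator
\[
 \nabla=-z\partial_t+(b\,\star_{\sigma+tb})\quad\text{on}\quad H\otimes F'[[t,z]].
\]
By Hensel's lemma, $b\,\star_{\sigma+tb}$ splits into two blocks. One vanishes at
$t=0$, where it lives on $A_0'$, and the other is invertible. The spectra are
disjoint, so the projector onto the first block lifts, order by order in $z$, to
a unique projector commuting with $\nabla$. By uniqueness, the resulting
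decomposition $\mathcal R\oplus\mathcal R'$ is $\Hg$-stable, and it is orthogonal
for the pairing $(u(-z),v(z))$.

For $\alpha\in P_1$ put $u_\alpha=L_{\sigma^++tb}^{-1}\,\alpha$. By (\ref{std}),
$\nabla u_\alpha=0$. By Proposition~\ref{van}(ii), $u_\alpha$ is a polynomial in
$z^{-1}$ of degree $\le n$. So it lies in $(\mathcal R\oplus\mathcal R')[z^{-1}]$.
Its component in $\mathcal R'[z^{-1}]$ is zero, since otherwise its leading
coefficient in $z$ would be killed by the invertible block.

Now set $t=0$. The $u_\alpha$, for $\alpha$ in a basis of $P_1$, are linearly
independent modulo $Q$. We obtain an $\Hg$-equivariant isometric embedding of
$P_1\otimes F'((z))$ in the nondegenerate space $\mathcal R|_{t=0}[z^{-1}]$,
which has the same multiplicities as $A_0'$. The cokernel surjects onto the dual
of $P_2\otimes F'((z))$, and $P_2$ is self-dual as an $\Hg$-module. This proves
(\ref{hull}).

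If $X$ has isolated singularities, then $P_0\cap H^i(Z)\cong IH^i(X)$ for
$i\ge n$. Take for $P_1$ and $P_2$ the even parts of $P_0\cap H^{\ge n}(Z)$ and
$P_0\cap H^{>n}(Z)$. By duality, $P_1\oplus P_2\cong IH^\even(X)$ as
$\Hg$-modules. For the odd part, apply (\ref{hull}) on $Z\times\mathcal E$ to the
odd parts of these two spaces tensored with $H^1(\mathcal E)$.
\end{proof}

\section{Further results}\label{further}

Since only (\ref{zar}) was used in the proof of Theorem~\ref{main}, the method
also applies to smooth varieties which are not minimal.

\begin{thm}\label{base}
Let $X$ and $Y$ be birational smooth projective varieties. Assume that the stable
base locus of $K_X$ has codimension at least $c\ge1$. Then
\[
 h^{p,q}(X)\le h^{p,q}(Y)\quad\text{if }\min(p,q)<c.
\]
In particular, $b_i(X)\le b_i(Y)$ for $i<2c$.
\end{thm}

\begin{proof}
Choose $m$ such that the base locus of $|mK_X|$ is the stable base locus $B$.
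Principalize the base ideal by a morphism $Z\to X$ which is an isomorphism
outside $B$. Every divisor over $B$ has discrepancy at least $c-1$. So (\ref{zar})
holds with $a=c-1$ and $U=X\setminus B$, where $m\Lambda$ is the moving part of the
system. The kernel of $H^i(X)\to H^i_\pure(U)$ has coniveau at least $c$. The
result now follows from the proof of Theorem~\ref{main}.
\end{proof}

\begin{rem}
The range in Theorem~\ref{base} is optimal for every $c$. For $c=1$, blow up a
point of an abelian surface. For $c\ge2$, take a general $c\times(c+1)$ matrix of
sections of a very ample line bundle on an abelian variety of dimension $c(c+1)$.
The locus where its rank is $\le1$ has dimension $2c$ and isolated singularities.
It has two small resolutions $X$ and $Y$, with exceptional fibres $\PP^c$ and
$\PP^{c-1}$ respectively. By adjunction $K_Y$ is ample. So the stable base locus
of $K_X$ is the union of the fibres $\PP^c$, which has codimension $c$. But
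$h^{c,c}(X)>h^{c,c}(Y)$.
\end{rem}

\begin{rem}
One would like to have $IH^i(X)\subset H^i(Y)$ for all $i$ and for every minimal
model $X$. For isolated singularities, Theorem~\ref{main2} leaves only the Tate
twists undecided. The obstacle is that rational curves through the singular
points may sweep out classes of coniveau $\ge a+2$. On these classes our argument
does not show that the operator $L_\sigma$ is admissible.
\end{rem}

\end{document}
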